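# Limits of maximal flats are universal, and border rank and smoothability are NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haettel classified the visual limits of maximal flats, and the limits of the corresponding Cartan subalgebras, in small rank. We show that in arbitrary rank both problems are universal: for every projective variety $X$ over $\mathbb Q$ there is a rational candidate which is a limit over a local field $K$ of characteristic zero exactly when $X(K)\neq\emptyset$. The same holds for tensors of minimal border rank and for smoothable algebras. It follows that recognizing limits of Cartan subalgebras, computing the border rank of a tensor, and deciding smoothability of a finite algebra are all NP-hard. Their real versions are $\exists\mathbb R$-complete.

## 1. Introduction

Throughout, $K$ is a local field of characteristic zero: $\mathbb R$, $\mathbb C$, or a finite extension of $\mathbb Q_p$. Limits are taken in the topology of $K$.

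### Four limit problems and what was known

**Visual limits of flats.** A divergent sequence of maximal flats in the symmetric space or Bruhat–Tits building of $\mathrm{SL}_n(K)$ subconverges to a subcomplex of the spherical building at infinity, called its visual limit. Haettel [H1] determined these limits for $n\le4$, and also in rank one and for classical groups of rank two. The only obstructions he found are conditions on cross-ratios and involutions. The complex case $n=4$ is the space of tetrahedra of [BGS].

**Limits of Cartan subalgebras.** Maximal flats correspond to the conjugates of the diagonal subalgebra of $\mathfrak{sl}_n(K)$, which we call *split Cartan subalgebras*. Their limits in the Grassmannian form the variety of reductions over $\mathbb C$ [IM], and the Chabauty compactification over $\mathbb R$ [H2]. See [CLV] for $\mathbb Q_p$. The limits are classified for $n\le4$. Leitner [Le] gave abelian non-limits for $n\ge5$ and records the classification as open.

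**Border rank.** The border rank of a tensor is the least $r$ such that it is a limit of tensors of rank at most $r$. An $n\times n\times n$ tensor is *concise* if its slices in each direction are linearly independent. Its border rank is then at least $n$. Describing the case of equality is [BCS, Problem 15.2], solved for $n\le5$ in [JLP].

Tensor *rank* is NP-hard [Hå], and is complete for the existential theory of the field [SŠ, Sh]. NP-hardness is also known for border completion rank [BIJL], and for slice rank and orbit closure containment [BILPS]. The complexity of border rank itself is stated as open in [BILPS], and I know of no later resolution.

**Smoothability.** Call a commutative unital $K$-algebra of dimension $n$ *split-smoothable* if its structure constants are a limit of those of algebras isomorphic to $K^n$. Over $\mathbb C$ this is ordinary smoothability. There is a complete criterion for $n\le8$ [CEVV], and there are syzygetic obstructions in general [EV]. Smoothability reduces to border rank [BL]. Jelisiejew [J] proved a universality theorem for singularities of Hilbert schemes of points, which does not address membership in the smoothable component. I know of no earlier hardness result for that problem.

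### Results

**Theorem A.** *Let $X\subset\mathbb P^{m-1}$ be defined by a finite list of quadratic forms over $\mathbb Q$. One can construct*

- *an abelian subalgebra $\mathfrak a\subset\mathfrak{sl}_n(\mathbb Q)$ of dimension $n-1$,*
- *a concise tensor $T\in\mathbb Q^n\otimes\mathbb Q^n\otimes\mathbb Q^n$,*
- *a finite-dimensional commutative local $\mathbb Q$-algebra $A$ whose maximal ideal has cube zero,*
- *a finite subcomplex $\mathcal C$ of the spherical building of some $\mathrm{SL}_{n'}(\mathbb Q)$,*

*such that, for every local field $K$ of characteristic zero, the following are equivalent.*

1. *$X(K)\ne\emptyset$.*
2. *$\mathfrak a\otimes K$ is a limit of split Cartan subalgebras.*
3. *$T$ has border rank $n$ over $K$.*
4. *$A\otimes K$ is split-smoothable.*
5. *$\mathcal C$ is a visual limit of maximal flats for $\mathrm{SL}_{n'}(K)$.*

*The objects $\mathfrak a$, $T$ and $A$ are computable in polynomial time.*

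Every projective variety is cut out by quadrics after a Veronese embedding, so $X$ is arbitrary. For example, $x^2+y^2=0$ gives one rational complex that is a visual limit over $\mathbb Q_p$ exactly when $p\equiv1\pmod4$.

**Corollary B.** *Over every $K$, the following problems with rational input are NP-hard under many-one reductions. Over $\mathbb R$ they are complete for the existential theory of the reals, $\exists\mathbb R$.*

- *Is a given abelian subalgebra of $\mathfrak{sl}_n$ a limit of split Cartan subalgebras?*
- *Does a given tensor of order three have border rank at most $r$? This is hard already for concise $n\times n\times n$ tensors and $r=n$.*
- *Is a given finite commutative algebra split-smoothable?*

**Corollary C.** *Unless the polynomial hierarchy collapses, the varieties of complex $n\times n\times n$ tensors of border rank at most $n$ cannot be cut out, even set-theoretically, by polynomials with constant-free arithmetic circuits of size $n^{O(1)}$.*

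### Method

To prove that something is not a limit, we must control every degenerating sequence. We do this by counting. Each approximating object carries $n$ rank-one matrices. The proposed limit carries $n-1$ explicit ones, each of which can attract at most one of the $n$, together with a copy of $X$. One of the $n$ must therefore converge to a point of $X$.

For smoothability, a rigidity lemma is needed before this count applies. Visual limits are treated by a Schubert problem. The letter $n$ is defined separately in each of Sections 3–5.

## 2. Rank-one points

For column vectors write $v^2=vv^{\mathsf T}$ and $u\cdot v=uv^{\mathsf T}+vu^{\mathsf T}$. Quadratic forms are dual to symmetric matrices through $\langle q,v^2\rangle=q(v)$. We usually omit extension of scalars from the notation.

For a space $W$ of symmetric $D\times D$ matrices, put
$$R(W)=\{[v]\in\mathbb P^{D-1}(K):v^2\in W\}.$$
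Call $[v]\in R(W)$ *simple* if $v\cdot v'\in W$ implies $v'\in Kv$. Equivalently, $[v]$ is a reduced isolated point of the scheme cut out by the quadrics $W^\perp$.

Let $L$ be the annihilator of the given quadratic forms, so that $R(L)=X(K)$. If $\dim L\le1$, then $X$ is empty or is one rational point, and we can tell which directly. In that case we replace $L$ by a fixed two-dimensional space with the same answer. So **assume $\dim L\ge2$.**

The first lemma is a form of the semicontinuity of intersection length.

**Lemma 1.** *Let $\Sigma\subset R(W)$ be a finite set of simple points. Suppose that $W$ is a Grassmannian limit of spaces $W_\nu$ of matrices, not necessarily symmetric, each containing $|\Sigma|+1$ pairwise non-proportional matrices of rank one. Then $R(W)\ne\Sigma$.*

*Proof.* Suppose $R(W)=\Sigma$. After passing to a subsequence, all the rank-one matrices converge projectively, and two have the same limit $[v^2]$. Choose a covector $\xi$ with $\xi(v)=1$. Scale these two matrices to $a_\nu b_\nu^{\mathsf T}$ and $a'_\nu b_\nu'^{\mathsf T}$, where $\xi$ takes the value $1$ on all four vectors. All four then tend to $v$. The difference of the two matrices is
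$$(a_\nu-a'_\nu)b_\nu^{\mathsf T}+a'_\nu(b_\nu-b'_\nu)^{\mathsf T}\in W_\nu .$$
Rescale and pass to a subsequence. We obtain $M=\alpha v^{\mathsf T}+v\beta^{\mathsf T}\in W$ with $(\alpha,\beta)\ne0$ and $\xi(\alpha)=\xi(\beta)=0$. Since $M$ is symmetric, $\alpha=M\xi=M^{\mathsf T}\xi=\beta$. Thus $v\cdot\alpha\in W$ with $\alpha\notin Kv$, contradicting simplicity. ∎

The next lemma puts prescribed elements of $L$ into the span of explicit rank-one matrices, without creating any other rank-one points.

**Lemma 2.** *Let $Q_1,\dots,Q_s\in L\otimes K$ be independent, with $s\ge1$. Put $D=m+3+12ms$ and $N=48ms$. There are explicit vectors $v_1,\dots,v_N\in K^D\supset K^m$, given by affine-linear functions of the $Q_i$ with rational coefficients, such that*
$$W=L+\langle v_1^2,\dots,v_N^2\rangle$$
*has the following properties.*

1. *The $v_j^2$ are independent, and their span meets $L$ in $\langle Q_1,\dots,Q_s\rangle$.*
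2. *The indices are partitioned into $s$ blocks, and $4Q_i=\sum_{j\in\text{block }i}\pm v_j^2$.*
3. *$R(W)=X(K)\sqcup\{[v_1],\dots,[v_N]\}$, and each $[v_j]$ is simple.*

*Proof.* **Construction.** Let $U=K^m\oplus\langle z_0,z_1,z_2\rangle$, and let $\varepsilon_j$ be the standard basis of $K^m$. For a symmetric matrix $Q$ put $b_j=\frac12Q\varepsilon_j$, so that $Q=\sum_j\varepsilon_j\cdot b_j$. For $j=1,\dots,m$, list the four vectors
$$z_0+\varepsilon_j+b_j,\qquad z_0+\varepsilon_j,\qquad z_0,\qquad z_0+b_j .$$
The alternating sum of their squares is $\varepsilon_j\cdot b_j$. Now insert $z_1,z_2$ after each of these $4m$ vectors. For $Q=Q_i$ this gives a cyclic sequence $u_{i,a}$, $a\in\mathbb Z/12m$, such that
$$\sum_a(-1)^au_{i,a}^2=Q_i .$$
Any three consecutive terms are independent, and no term lies in $K^m$.

Let $Y$ have basis $e_{i,a}$, and put $K^D=U\oplus Y$. The $v_j$ are the vectors
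$$u_{i,a}\pm e_{i,a}\pm e_{i,a+1}.$$
For fixed $(i,a)$, their four squares have the same span as
$$u_{i,a}\cdot e_{i,a},\qquad u_{i,a}\cdot e_{i,a+1},\qquad e_{i,a}\cdot e_{i,a+1},\qquad G_{i,a}=u_{i,a}^2+e_{i,a}^2+e_{i,a+1}^2,\tag{2.1}$$
and their sum is $4G_{i,a}$. Since $\sum_a(-1)^aG_{i,a}=Q_i$, property 2 holds.

**Property 1.** Consider a combination of the matrices (2.1) that is supported on the $U\times U$ block. The $U\times Y$ block forces the coefficients of the first two families to vanish. The off-diagonal $Y\times Y$ entries do the same for the third family. The diagonal $Y\times Y$ entries force the coefficient of $G_{i,a}$ to have the form $(-1)^a\gamma_i$. So the combination equals $\sum\gamma_iQ_i$.

This proves property 1. It also shows that the elements of $W$ supported on $U\times U$ are exactly those of $L$. In particular, $u_{i,a}^2\notin W$.

**Property 3.** Every element of $W$ satisfies the following linear conditions.

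- (P1) Its off-diagonal $Y\times Y$ entries vanish, except between $(i,a)$ and $(i,a\pm1)$.
- (P2) For each $i$, the alternating sum of its diagonal entries at the positions $(i,a)$ vanishes.
- (P3) The $U$-part of its column $(i,a)$ lies in $\langle u_{i,a-1},u_{i,a}\rangle$.

The points of $R(W)$ with zero $Y$-part are those of $R(L)$. For the others, work over $\mathcal O=K[\epsilon]/(\epsilon^2)$. Let $w=x+y\in(U\oplus Y)\otimes\mathcal O$ satisfy $w^2\in W\otimes\mathcal O$, with some coordinate $y_{i,a}$ a unit. It suffices to show that $w$ is a multiple of some $v_j$, since this determines both the points and their tangent spaces.

Drop the index $i$. By (P1), $y$ is supported on $a-1,a,a+1$, and $y_{a-1}y_{a+1}=0$. By (P2), $y_a^2=y_{a-1}^2+y_{a+1}^2$. Hence one of $y_{a\pm1}$ is a unit and the other is zero. After shifting $a$ if necessary and scaling, $y=e_a\pm e_{a+1}$.

Apply (P3) to the columns $a$ and $a+1$. This gives $x=\beta u_a$ with $\beta\in\mathcal O$. Modulo the matrices (2.1), we then have $w^2\equiv(\beta^2-1)u_a^2$. As $u_a^2\notin W$, we get $\beta=\pm1$. ∎

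## 3. Cartan subalgebras and border rank

The following lemma is an instance of Gale duality. For $n=4$ and $\dim B=2$, its hypothesis is, up to scaling the vectors, the equality of cross-ratios in Haettel's limits of type (L).

**Lemma 3.** *Let $K^n=B\oplus C$, and view $C^*$ as the covectors vanishing on $B$. Suppose that $b_1,\dots,b_n\in B$ and $c_1,\dots,c_n\in C^*$ satisfy $\sum b_i\otimes c_i=0$. Then there are bases $(w_i^\nu)$ of $K^n$, with dual bases $(w_i^{\nu*})$, and nonzero scalars $\epsilon_\nu\to0$ such that*
$$w_i^\nu\to b_i,\qquad \epsilon_\nu w_i^{\nu*}\to c_i .$$

*Proof.* The data are maps $c:C\to K^n$ and $b:K^n\to B$ with $bc=0$. Suppose first that $c$ is injective and $b$ is surjective. Choose a retraction $\rho$ of $c$, and let $\sigma$ be the section of $b$ with image $\ker\rho$. The isomorphism $g_\epsilon=(b,\epsilon\rho):K^n\to B\oplus C$ has inverse
$$(\beta,\gamma)\mapsto\sigma(\beta)+\epsilon^{-1}c(\gamma).$$
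As $\epsilon\to0$, the columns of $g_\epsilon$ give the required bases.

In general, choose a subspace $E$ of dimension $\dim C$ with $\operatorname{im}c\subset E\subset\ker b$. Approximate $c$ by isomorphisms $C\to E$, and approximate $b$ by isomorphisms $K^n/E\to B$. Then take a diagonal sequence. ∎

Apply Lemma 2 to a rational **basis** $Q_1,\dots,Q_s$ of $L$. Then $\dim W=N$. Put $n=N+1$, and note that $n\ge2D$. Let $\mathfrak a$ consist of the $n\times n$ matrices whose upper right $D\times D$ corner lies in $W$ and whose other entries vanish. The product of any two elements of $\mathfrak a$ is zero.

**Proof of (1) ⇒ (2).** Let $[x]\in X(K)$, and write $x^2=\sum\gamma_iQ_i$. Suppose first that all $\gamma_i\neq0$. By Lemma 2,
$$\sum_{j=1}^N\lambda_jv_j^2-x^2=0\qquad\text{with all }\lambda_j\ne0 .$$
Let $B$ be spanned by the first $D$ coordinate vectors of $K^n$, and $C$ by the others. Placed in the corner, this relation reads $\sum_{j=1}^nb_j\otimes c_j=0$, and its first $n-1$ terms are a basis of $\mathfrak a$.

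Take the bases of Lemma 3 and their projectors $P_j^\nu=w_j^\nu\otimes w_j^{\nu*}$. The matrices $\epsilon_\nu(P_j^\nu-\frac1n\mathrm{Id})$ span a split Cartan subalgebra and tend to $b_j\otimes c_j$. So these subalgebras tend to $\mathfrak a$.

In general, the bases of $L\otimes K$ in which $x^2$ has no zero coordinate are dense. The space $\mathfrak a$ depends continuously on the basis, and the set of limits is closed. So the conclusion still holds.

**Proof of (2) ⇒ (1).** Let $\mathfrak h_\nu\to\mathfrak a$ be split Cartan subalgebras, with projectors $P^\nu_1,\dots,P^\nu_n$. Let $\kappa$ extract the upper right $D\times D$ corner. It is injective on $\mathfrak a$, so $\kappa(\mathfrak h_\nu)\to W$ in the Grassmannian. Since $\kappa(\mathrm{Id})=0$, the space $\kappa(\mathfrak h_\nu)$ contains every $\kappa(P_j^\nu)$.

For a Zariski-dense open set of bases, these $n$ corners have rank one and are pairwise non-proportional. We may assume this after perturbing each $\mathfrak h_\nu$ slightly. Since $n=N+1$, Lemmas 1 and 2 give $X(K)\ne\emptyset$.

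**Proof of (2) ⇔ (3).** Let $T$ have as slices $\mathrm{Id}$ and a basis of $\mathfrak a$. It is concise. The equivalence is standard (see [LM]), and we include the argument.

If (2) holds, the slices are limits of simultaneously diagonalizable tuples. So $T$ has border rank $n$.

Conversely, let $T_\nu\to T$ have rank at most $n$. For large $\nu$, the slices of $T_\nu$ are independent, so their span $E_\nu$ is spanned by $n$ matrices of rank one. Let $g_\nu\to\mathrm{Id}$ be the first slice. Then $g_\nu^{-1}E_\nu$ is spanned by rank-one matrices $a_jb_j^{\mathsf T}$ and contains $\mathrm{Id}=\sum\lambda_ja_jb_j^{\mathsf T}$. Hence $(a_j)$ and $(\lambda_jb_j)$ are dual bases, and $g_\nu^{-1}E_\nu$ is conjugate to the diagonal algebra. Its traceless part tends to $\mathfrak a$. ∎

## 4. Smoothability

When points collapse to a local algebra, the count of Lemma 1 is not directly available. We therefore attach $W$ to a large rigid configuration, which determines the quadratic equations of any smoothing after rescaling. The rigidity argument is in the tradition of the negative-weight tangent computations of Iarrobino and Emsalem [IE]. It must, however, tolerate a bounded number of syzygies that fail to lift.

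### 4.1 A triple system

In this section, apply Lemma 2 to a rational basis of a **hyperplane** of $L$. Thus $\dim W=N+1$. Put $\tau=2D$ and $\delta=\tau^3$, and choose a prime $p$ with $100\delta<p\le200\delta$.

We use a construction of Ruzsa–Szemerédi type. The *vertices* are the $d=3p^2$ elements of $\{0,1,2\}\times\mathbb F_p^2$, arranged in three layers. The $p^3$ *lines* are
$$\{(0,g),\,(1,g+\sigma),\,(2,g+2\sigma)\},\qquad g\in\mathbb F_p^2,\quad\sigma\in\{(t,t^2):t\in\mathbb F_p\}.$$
Distinct vertices on a common line are *adjacent*, or *neighbours*. We need four facts.

- (G1) Each vertex lies on $p$ lines, and two lines share at most one vertex. So each vertex has $2p$ neighbours.
- (G2) Three pairwise adjacent vertices form a line.
- (G3) Two distinct vertices have at most two common neighbours.
- (G4) Let $f$ be a function on a set of vertices. If every $b$ in its domain has at least $1.8p$ neighbours $c$ in the domain with $f(c)=f(b)$, then $f$ is constant.

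Fact (G1) is immediate. For (G2), the equation $\sigma+\sigma'=2\sigma''$ on the parabola forces $\sigma=\sigma'=\sigma''$.

For (G3), suppose first that the two vertices are in the same layer. Each other layer leads to an equation $\sigma-\sigma'=c\neq0$, which has at most one solution. If they are in different layers, the third layer leads to $\alpha\sigma-\beta\sigma'=c$ with $\alpha,\beta$ distinct and nonzero. Eliminating one parameter gives a quadratic with leading coefficient $\alpha-\alpha^2/\beta\neq0$.

For (G4), count paths of length two from a vertex and use (G3). Every nonempty level set has at least $1.8p(1.8p-1)/2>d/2$ elements, so there is only one.

### 4.2 The algebra

Choose a set $\Theta$ of $\tau$ vertices in layer $0$, grouped into $D$ pairs of *twins* $a,a'$. Let $\iota:K^D\to K^\Theta\subset K^d$ repeat each coordinate on a pair of twins.

Let $S$ be the polynomial ring with one variable $x_a$ for each vertex. Let $I\subset S_2$ be spanned by the following *generators*:

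- (M) $x_ax_b$, where $a,b$ are distinct, non-adjacent, and not both in $\Theta$;
- (B) $x_a(x_b-x_c)$, where $\{a,b,c\}$ is a line;
- (S) $x_a^2$, where $a\notin\Theta$;
- (Q) the quadratic forms $q$ in the variables of $\Theta$ with $q\circ\iota\in W^\perp$.

Define
$$A=S/(I+S_{\ge3}),\qquad n=\dim A=1+d+p^3+(N+1).$$

For a line $\ell=\{a,b,c\}$, the monomials $x_ax_b,x_bx_c,x_ax_c$ have a common class $[\ell]\in S_2/I$. Let $\omega_\ell(q)$ be the sum of their coefficients in $q$. Then $\omega_\ell$ vanishes on $I$, and $\omega_\ell([\ell'])$ is $1$ if $\ell=\ell'$ and $0$ otherwise. In particular the classes $[\ell]$ are independent.

Write $e_a$ for the coordinate vectors of $K^d$, and put $e_\ell=\sum_{a\in\ell}e_a$.

**Proof of (1) ⇒ (4).** Let $[x]\in X(K)$. The algebra depends continuously on $Q_1,\dots,Q_s$, and split-smoothability is a closed condition. So we may perturb the $Q_i$ in $L\otimes K$ and assume $x^2\notin\langle Q_1,\dots,Q_s\rangle$.

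Put $v_{N+1}=x$. Then $v_1^2,\dots,v_{N+1}^2$ is a basis of $W$, and $I$ is the common kernel of the $\omega_\ell$ and the evaluations at the $\iota v_j$. Consider the $n$ points
$$0,\qquad\epsilon^2e_a,\qquad\epsilon^2e_\ell,\qquad\epsilon\,\iota v_j .$$
For $f\in S$ with quadratic part $f_2$, put $D_af=\epsilon^{-2}(f(\epsilon^2e_a)-f(0))$. As $\epsilon\to0$, we have $D_af\to\partial_af(0)$ and
$$\epsilon^{-4}\Big(f(\epsilon^2e_\ell)-f(0)-\epsilon^2\sum_{a\in\ell}D_af\Big)\to\omega_\ell(f_2),$$
$$\epsilon^{-2}\Big(f(\epsilon\,\iota v_j)-f(0)-\epsilon\sum_a(\iota v_j)_aD_af\Big)\to f_2(\iota v_j).$$
Together with $f\mapsto f(0)$, the limits are $n$ independent functionals with common kernel $I+S_{\ge3}$. So the structure constants of the coordinate ring of the $n$ points, in a fixed monomial basis of $A$, converge to those of $A$. ∎

### 4.3 Rigidity

Let $q_{aa}$ denote the coefficient of $x_a^2$ in $q$. For $t\in K$, put
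$$J_t=\Big\{q-t\sum_aq_{aa}x_a:\ q\in I\Big\}\subset S_{\le2}.$$

**Lemma 4.** *Let $J=\{q+\phi(q)+\chi(q):q\in I\}$, where $\phi:I\to S_1$ and $\chi:I\to K$ are linear. Suppose that $S_{\le1}J$ has codimension at least $n$ in $S_{\le3}$. Then a translation of $K^d$ takes $J$ to some $J_t$.*

*Proof.* **Step 0: few syzygies fail to lift.** We claim that every monomial $x_ax_bx_c$ with $c\notin\Theta$ lies in $S_1I$. This is clear unless $a$ and $c$ are adjacent, say on the line $\ell$. Let $c_1,c_2$ be the vertices of $\ell$ in layers $1$ and $2$. Modulo $S_1I$, the monomial equals $x_{c_1}x_{c_2}x_b$. If $b\notin\ell$, this is divisible by a generator (M), by (G2). If $b\in\ell$, it is congruent to a multiple of a generator (S). This proves the claim, and so $\dim S_3/S_1I\le\delta$.

Put $J^+=S_{\le1}J\cap S_{\le2}$. The codimension of $S_{\le1}J$ in $S_{\le3}$ equals
$$\dim S_3/S_1I+n-\dim J^+/J .$$
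Therefore $\dim J^+/J\le\delta$. Let $\mathcal N\subset S_2/I$ be the space of quadratic parts of $J^+$. Then $\dim\mathcal N\le\delta$, and for $l_i\in S_1$ and $q_i\in I$,
$$\sum l_iq_i=0\quad\Longrightarrow\quad\sum l_i\phi(q_i)\in\mathcal N .\tag{4.1}$$

Let $\Omega$ be a set of at most $\tau$ vertices. Call a vertex $c$ *far from $\Omega$* if $c\notin\Omega\cup\Theta$ and $c$ has no neighbour in $\Omega$. Then $x_ax_c$ is a generator (M) for all $a\in\Omega$. By (G3), a vertex outside $\Omega$ has at most $4\tau$ neighbours that are not far from $\Omega$.

Below, $q$ is a generator and $\Omega$ is the set of vertices whose variables occur in it. Thus $|\Omega|\le\tau$.

**Step 1: $\phi(q)$ involves only the variables of $\Omega$.** Write $h=\phi(q)=\sum h_ax_a$. Write $q=\sum_{a\in\Omega}l_ax_a$, with each $l_a$ linear in the variables of $\Omega$. For $c$ far from $\Omega$, (4.1) gives
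$$x_ch-\sum_al_a\phi(x_ax_c)\in\mathcal N .$$
If $\ell\cap\Omega=\emptyset$, then $\omega_\ell$ kills the sum. So the matrix $(\omega_\ell(x_ch))$, with rows indexed by far vertices $c$ and columns by lines $\ell$ disjoint from $\Omega$, has rank at most $\delta$.

Its entry is $\sum_{b\in\ell\setminus c}h_b$ if $c\in\ell$, and is zero otherwise. Each column therefore has at most three nonzero entries. Choosing a basis among the columns shows that at most $3\delta$ rows are nonzero.

Call $c$ *quiet* if it is far from $\Omega$ and its row is zero. Since $p>4\tau+3\delta$, every $u\notin\Omega$ lies on a line $\{u,c,c'\}$ with $c,c'$ quiet. Then
$$h_u+h_c=h_u+h_{c'}=0 .$$
If $u$ is itself quiet, then also $h_c+h_{c'}=0$, so $h_u=0$. Thus $h$ vanishes at all quiet vertices. The displayed equation now gives $h_u=0$ for every $u\notin\Omega$.

**Step 2: after a translation, $\phi$ vanishes on (M).** By Step 1, for each generator (M) we can write
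$$\phi(x_ax_b)=f_a(b)x_b+f_b(a)x_a .$$
Fix $a$. Let $b,c$ be in the domain of $f_a$ and on a common line $\ell$. The syzygy $x_c(x_ax_b)=x_b(x_ax_c)$ gives $(f_a(b)-f_a(c))[\ell]\in\mathcal N$. So $f_a$ takes two different values on at most $\delta$ lines.

A vertex in the domain of $f_a$ has at most $\tau+2$ neighbours outside that domain. Since $2\delta+\tau+2<0.2p$, fact (G4) shows that $f_a$ is constant. Substitute $x_a-f_a$ for $x_a$, for all $a$. The hypothesis of the lemma is preserved, so Steps 0 and 1 still apply, and now $\phi$ vanishes on (M).

**Step 3: $\phi(q)=-t\sum q_{aa}x_a$ for a single $t$.** Let $u\in\Omega$, and write
$$q=q_{uu}x_u^2+\sum_{a\in\Omega\setminus u}l_ax_a .$$
Let $\ell=\{u,c,c'\}$ be a line with $c$ far from $\Omega\setminus u$. All but $4\tau$ neighbours $c$ of $u$ qualify. By Step 1, $x_c\phi(q)$ has class $\phi(q)_u[\ell]$ in $S_2/I$.

If $q$ is of type (B), then $q_{uu}=0$, so $x_cq$ is a combination of generators (M). Hence $\phi(q)_u[\ell]\in\mathcal N$ for more than $\delta$ lines, and $\phi(q)_u=0$. So $\phi$ vanishes on (B).

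For a general generator, use the identity
$$x_u^2x_c-x_ux_c^2=x_u\big(x_c(x_u-x_{c'})\big)+x_c\big(x_u(x_{c'}-x_c)\big).$$
It shows that $x_cq-q_{uu}x_ux_c^2$ is a combination of generators (M) and (B). By Step 1 we may write $\phi(x_c^2)=-t_cx_c$ for $c\notin\Theta$. Then (4.1) gives
$$(\phi(q)_u+q_{uu}t_c)[\ell]\in\mathcal N .$$
Thus $\phi(q)_u=-q_{uu}t_c$ for all but at most $4\tau+2\delta<0.2p$ neighbours $c$ of $u$.

Taking $q=x_u^2$ with $u\notin\Theta$ and using (G4), we find that $t_c$ is a constant $t$. The formula for every generator follows.

**Step 4: $\chi=0$.** The element of $J$ above $q$ now has the form $\tilde q=\sum_{a\in\Omega}l'_ax_a+\chi(q)$, with each $l'_a$ affine-linear in the variables of $\Omega$. For every $c$ far from $\Omega$, the space $J^+$ contains
$$x_c\tilde q-\sum_al'_a\big(x_ax_c+\chi(x_ax_c)\big)=\chi(q)x_c-\sum_a\chi(x_ax_c)\,l'_a .$$
If $\chi(q)\ne0$, these are more than $\delta$ independent elements of $S_{\le1}$. But $J\cap S_{\le1}=0$ and $\dim J^+/J\le\delta$. Hence $\chi(q)=0$. ∎

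**Lemma 5.** *Let $\widehat X\subset\mathbb P^d$ be the scheme cut out by the homogenization of $J_1$ with a new variable $x_0$. Its $K$-points are a copy of $X(K)$ and $n-1$ further points, each reduced and isolated. The hyperplane $x_0=0$ contains the copy of $X(K)$ and exactly $N$ of the further points.*

*Proof.* For twins $a,a'$ and for $b\in\Theta\setminus\{a,a'\}$, the generators (Q) give the equations
$$x_a(x_a-x_{a'}-x_0)=0,\qquad x_{a'}(x_{a'}-x_a-x_0)=0,\qquad x_b(x_a-x_{a'})=0 .\tag{4.2}$$

Consider the chart $x_0=1$. Multiply the first equation by $x_{a'}$, the second by $x_a$, and add. This gives $x_ax_{a'}=0$. It follows that $x_a^2=x_a$ and $x_ax_b=0$. By (S), the variables outside $\Theta$ are also idempotent. So this chart is finite and reduced.

The support of a point in this chart consists of pairwise adjacent vertices. By (G2) and (B), it is empty, a vertex, or a line. So the points are $0$, the $e_a$ and the $e_\ell$, all of which do satisfy the equations. There are $1+d+p^3$ of them.

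At a point with $x_0=0$, the coordinates outside $\Theta$ vanish by (S). By (4.2), $x_a=x_{a'}\ne0$ for some pair of twins. Work on the open subscheme where $x_ax_{a'}$ is invertible. There the equations (4.2) imply that $x_0=0$ and that every pair of twin coordinates is equal.

Let $c\notin\Theta$. If $c$ is non-adjacent to $a$ or to $a'$, then $x_c=0$ by (M). Otherwise take the line $\{a,c,c'\}$. By (B), $x_c=x_{c'}$. By (G1) and (G2), $c'$ is not adjacent to $a'$, so again $x_c=0$.

Thus, near $x_0=0$, the scheme $\widehat X$ is the image under $\iota$ of the scheme cut out by $W^\perp$. Lemma 2 finishes the proof, since $1+d+p^3+N=n-1$. ∎

### 4.4 Proof of (4) ⇒ (1)

Take split algebra structures on the vector space $A$ that converge to the given one. Their units converge as well. Map $S$ to each of these algebras by sending $x_a$ to its class in $A$. For large $\nu$ the map is surjective on $S_{\le2}$.

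This gives sets $Z_\nu\subset K^d$ of $n$ points that impose independent conditions on $S_{\le2}$. Their equations of degree at most two form spaces
$$J^\nu=\{q_\nu+\phi_\nu(q)+\chi_\nu(q):q\in I\},$$
where the linear maps $q\mapsto q_\nu\in S_2$ tend to the inclusion of $I$. Translating or dilating $Z_\nu$ does not change $q_\nu$.

Every variable occurs in a generator (M). So the maps $q\mapsto\partial_cq$, for $c\in K^d$, form a $d$-dimensional subspace $\Delta\subset\operatorname{Hom}(I,S_1)$. Fix a complement $\Delta'$. Translations change $\phi_\nu$ by the maps $q\mapsto\partial_cq_\nu$. For large $\nu$, we may therefore translate $Z_\nu$ so that $\phi_\nu\in\Delta'$.

*Case 1: $(\phi_\nu,\chi_\nu)=0$ for infinitely many $\nu$.* For these $\nu$, $J^\nu$ is the space of all quadratic forms vanishing on $Z_\nu$. Its annihilator among symmetric $d\times d$ matrices is spanned by matrices of rank one, has dimension greater than $N$, and tends to $I^\perp$. The scheme cut out by $I$ is $\widehat X\cap\{x_0=0\}$. Lemmas 5 and 1 give $X(K)\ne\emptyset$.

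*Case 2: otherwise.* Dilating by $\lambda$ replaces $(\phi_\nu,\chi_\nu)$ by $(\lambda\phi_\nu,\lambda^2\chi_\nu)$. After suitable dilations and passage to a subsequence,
$$(\phi_\nu,\chi_\nu)\to(\phi,\chi)\ne0,\qquad\phi\in\Delta' .$$
Let $J$ be the limit of the $J^\nu$. Each $S_{\le1}J^\nu$ vanishes on $Z_\nu$, so it has codimension at least $n$ in $S_{\le3}$. By semicontinuity of rank, the same holds for $S_{\le1}J$.

By Lemma 4, $J$ is a translate of some $J_t$. If $t=0$, then $\phi\in\Delta\cap\Delta'=0$. The translation is then trivial and $\chi=0$, a contradiction. So $t\ne0$. After applying one fixed affine transformation to all the $Z_\nu$, we may assume that $J=J_1$.

Now homogenize. The annihilator of $J^\nu$ contains the $n$ pairwise non-proportional matrices $(1,z)^2$ with $z\in Z_\nu$, and it tends to the annihilator of $J_1$. Lemmas 5 and 1 give $X(K)\neq\emptyset$. ∎

## 5. Visual limits

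The spherical building of $\mathrm{SL}_n(K)$ is the flag complex of proper nonzero subspaces of $K^n$. A *morphism* from the model apartment is an inclusion-preserving map $f$ from subsets $E\subset[n]$ to subspaces, with $\dim f(E)=|E|$. The *marked apartments* are the morphisms $f(E)=\langle w_i:i\in E\rangle$ given by bases.

We use [H1, Theorem 1]: the visual limits of divergent sequences of maximal flats are exactly the images of the non-injective morphisms that are limits of marked apartments.

**Lemma 6.** *There are $r\ge8$ and subspaces $H_1,\dots,H_h\subset\mathbb Q^r$ of codimension two, with $H_i+H_j=\mathbb Q^r$ for $i\ne j$, having the following property. For every $K$, we have $X(K)\ne\emptyset$ if and only if some two-dimensional subspace $\Lambda\subset K^r$ meets every $H_j$ nontrivially.*

*Proof.* A plane $\Lambda$ meets $\ker\xi\cap\ker\eta$ nontrivially exactly when $\xi\wedge\eta$ vanishes on $\Lambda$. So we look for decomposable 2-forms.

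Work first in $L\oplus L$, and write $\alpha',\alpha''$ for the two pullbacks of $\alpha\in L^*$. Take the forms $\alpha'\wedge\beta'$ and $\alpha''\wedge\beta''$, with $\alpha\ne\beta$ in a basis of $L^*$. They all vanish on $\Lambda$ exactly when
$$\Lambda=\langle(M,0),(0,M')\rangle,\qquad M,M'\ne0 .$$
On this basis of $\Lambda$, the form $(\alpha'+\delta'')\wedge(\gamma'+\beta'')$ takes the value
$$\alpha(M)\beta(M')-\gamma(M)\delta(M').$$
With finitely many such forms we can require that $M'$ be proportional to $M$, and then that all $2\times2$ minors of $M$ vanish. The resulting system has a solution exactly when $X(K)\ne\emptyset$.

To obtain transversality, put $\mathbb Q^r=L\oplus L\oplus Y$ with $\dim Y=4$. Add a general element of $Y^*$ to each factor of each form. Then append general forms $y\wedge\theta$ with $y\in Y^*$, enough to span $Y^*\wedge(\mathbb Q^r)^*$. The appended forms vanish on $\Lambda$ exactly when $\Lambda\subset L\oplus L$, so the solutions are unchanged. For general choices, the four factors of any two forms restrict to a basis of $Y^*$. Hence $H_i+H_j=\mathbb Q^r$. ∎

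### The complex

Put $k=r-2$. Let $[n]=E_0\sqcup E_1\sqcup\dots\sqcup E_h$, where $|E_0|=r+1$ and $|E_j|=k$ for $j\ge1$. Choose general vectors $b_1,\dots,b_n\in B=\mathbb Q^r$ subject to $b_i\in H_j$ for $i\in E_j$, $j\ge1$.

Any $r$ of them are independent. This follows from Rado's theorem: a list of subspaces has an independent transversal if any $j$ members span a space of dimension at least $j$. In particular, the vectors indexed by $E_j$ are a basis of $H_j$.

Let $C=\mathbb Q^{n-r}$. Choose an isomorphism $c=(c_1,\dots,c_n)$ from $C$ onto the kernel of $b:\mathbb Q^n\to B$. Any $n-r$ of the $c_i$ are independent. As before, view them as covectors on $B\oplus C$.

Let $\varepsilon_i$ be the standard basis of $B$. Put $F_j=\langle\varepsilon_1,\dots,\varepsilon_j\rangle$ and $F'=F_{k-1}+\langle\varepsilon_{k+1}\rangle$. Define
$$f(E)=\begin{cases}F'&\text{if }E\in\{E_1,\dots,E_h\},\\ F_{|E|}&\text{for the other }E\text{ with }|E|\le r,\\ \bigcap_{i\notin E}\ker c_i&\text{if }|E|\ge r.\end{cases}$$
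This is a non-injective morphism. Let $\mathcal C$ be its image.

**The image determines $f$ up to relabelling.** Let $f'$ be a morphism with image $\mathcal C$. The complex has exactly $n$ hyperplanes among its vertices. After relabelling, $f'([n]\setminus i)=\ker c_i$, and so $f'=f$ on sets of size at least $r$. They also agree on smaller sets of size other than $k$, since $\mathcal C$ has only one vertex of each such dimension.

The subspaces $f(E)$ with $|E|=r+1$ are distinct. Looking at the edges that join them to $F'$, we see that an $(r+1)$-set contains a member of $f'^{-1}(F')$ exactly when it contains one of $E_1,\dots,E_h$.

Any $k$-set can be extended to an $(r+1)$-set by adding three elements of $E_0$. Doing this to a member of $f'^{-1}(F')$ shows that it is one of $E_1,\dots,E_h$. Doing it to $E_j$ then shows that $f'(E_j)=F'$. So $f'=f$.

Thus (5) holds if and only if $f$ is a limit of marked apartments.

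**Proof of (5) ⇒ (1).** Let bases $(w_i^\nu)$ define marked apartments tending to $f$. Scale them so that $w_i^{\nu*}\to c_i$. Let $\pi$ be the projection onto $B$ along $C$.

The matrix with columns $\pi w_i^\nu$ has kernel $\{(w_i^{\nu*}(\gamma))_i:\gamma\in C\}$, which tends to $\ker b$. Hence
$$\pi w_i^\nu=g_\nu b_i^\nu,\qquad g_\nu\in\mathrm{GL}(B),\quad b_i^\nu\to b_i .$$
After scaling and passing to a subsequence, $\bigwedge^kg_\nu$ tends to a nonzero map $\Gamma$. For $|E|=k$, put $b_E=\bigwedge_{i\in E}b_i$. Since $g_\nu\langle b_i^\nu:i\in E\rangle\to f(E)$, we have
$$\Gamma(b_E)\in\textstyle\bigwedge^kf(E).$$

The $b_E$ with $E\subset E_0$ span $\bigwedge^kB$. So $\Gamma=\xi(\,\cdot\,)\,\varepsilon_1\wedge\dots\wedge\varepsilon_k$ for a nonzero $k$-form $\xi$. This form is a limit of multiples of the wedge of the first $k$ rows of $g_\nu$. It is therefore decomposable, and its kernel $\Lambda$ has dimension two.

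For $j\ge1$, the vector $\Gamma(b_{E_j})$ lies in $\bigwedge^kF_k\cap\bigwedge^kF'=0$. So $\xi(b_{E_j})=0$, which says that $\Lambda\cap H_j\ne0$. Lemma 6 gives $X(K)\neq\emptyset$.

**Proof of (1) ⇒ (5).** Take $\Lambda$ as in Lemma 6. Apply an element of $\mathrm{GL}(B)$ to $\Lambda$ and to the $b_i$, so that $\Lambda=\langle\varepsilon_{r-1},\varepsilon_r\rangle$. This changes neither $c$ nor $f$.

For an $r\times n$ matrix and $|E|\le r$, let $\Delta_E$ be the minor on the columns $E$ and the first $|E|$ rows. Let $\Delta'_j$ be the minor on the columns $E_j$ and the rows $1,\dots,k-1,k+1$. The matrix $b$ lies in
$$\mathcal B=\{\Delta_{E_1}=\dots=\Delta_{E_h}=0\}.$$
This set is the image of an affine space over $K$ under a polynomial map, because the $E_j$ are disjoint and a singular $k\times k$ matrix factors through $K^{k-1}$.

No other $\Delta_E$ vanishes identically on $\mathcal B$. To see this, fill the columns $E$ with $\varepsilon_1,\dots,\varepsilon_{|E|}$ and the other columns with zeros. If $E\supsetneq E_j$, place $\varepsilon_{|E|}$ in a column of $E_j$. There is at most one such $j$, since $2k>r$. Similarly, no $\Delta'_j$ vanishes identically on $\mathcal B$.

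So $b$ is a limit of matrices $b'\in\mathcal B$ at which all these other minors are nonzero. Choose isomorphisms $c':C\to\ker b'$ tending to $c$. By Lemma 3, the morphism
$$E\mapsto\langle b'_i:i\in E\rangle\quad(|E|\le r),\qquad E\mapsto\bigcap_{i\notin E}\ker c'_i\quad(|E|\ge r)$$
is a limit of marked apartments.

Apply $\operatorname{diag}(t^r,t^{r-1},\dots,t)\oplus\mathrm{Id}_C$ and let $|t|\to\infty$. The subspaces with $|E|\ge r$ are fixed. For smaller $E$, the dominant Plücker coordinate is $\Delta_E$, except when $E=E_j$, where it is $\Delta'_j$. The limit is therefore $f$ with $c'$ in place of $c$. Letting $c'\to c$ shows that $f$ is a limit of marked apartments. ∎

This proves all the equivalences in Theorem A. The constructions of $\mathfrak a$, $T$ and $A$ use only rational linear algebra in polynomially bounded dimension and the choice of a polynomially bounded prime. So they run in polynomial time, and Theorem A is proved.

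## 6. Proofs of the corollaries

**Corollary B.** The Partition problem asks whether given integers $a_1,\dots,a_m$ satisfy $\sum\pm a_i=0$ for some choice of signs. It is NP-complete. Over any $K$, it is equivalent to the existence of a nonzero solution of
$$x_i^2=x_1^2\quad(2\le i\le m),\qquad\Big(\sum a_ix_i\Big)^2=0 .$$
Theorem A now gives NP-hardness.

It is $\exists\mathbb R$-hard to decide whether polynomials of degree at most two have a common zero in the unit ball [Sc]. Homogenize them with a variable $x_0$, and add the equation $\sum x_i^2+y^2=x_0^2$. Theorem A then gives $\exists\mathbb R$-hardness.

For membership in $\exists\mathbb R$, each real problem has the following form: for every $\epsilon>0$ there is $x$ with $F(x)=0$ and $G(x)<\epsilon$. Here $F$ and $G$ are explicit polynomials of bounded degree, and $G$ is the squared distance to the input. The variable $x$ describes a tensor decomposition, a simultaneous diagonalization, or an isomorphism with $\mathbb R^n$. The condition holds exactly when the origin lies in the closure of
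$$\{(y,\eta,\epsilon):\ \eta>0,\ F(y/\eta)=0,\ G(y/\eta)<\epsilon\}.$$
Deciding whether a point lies in the closure of a given semialgebraic set is in $\exists\mathbb R$ [BC]. ∎

**Corollary C.** We use the argument of [BIJL, BILPS]. Suppose that such equations exist. If an integer tensor has border rank greater than $n$, a certificate is a small circuit that vanishes identically on $\sum_{i=1}^na_i\otimes b_i\otimes c_i$ and does not vanish at the tensor. Both conditions can be checked by randomized polynomial identity testing. By Corollary B, after clearing denominators, this gives $\mathsf{coNP}\subset\mathsf{MA}$, which collapses the polynomial hierarchy. ∎
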